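\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title[Algebraic classes in $KR$-theory]{Algebraic classes in the $KR$-theory of real threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective threefold over $\R$ which is uniruled or has trivial canonical bundle. We prove that a class in $KR^0(X)$ comes from algebraic vector bundles defined over $\R$ exactly when its Chern character is of Hodge type. In particular, every class in $KR^0$ of a real Calabi--Yau threefold is algebraic. The same argument proves the real integral Hodge conjecture for $X$. This answers a question of Benoist and Wittenberg for projective threefolds and includes all real abelian threefolds. The main step is an existence theorem for real Noether--Lefschetz loci, which we deduce from the Ax--Schanuel theorem. Finally, we use the Real Fourier--Mukai transform to obtain a twisted version for abelian threefolds.
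\end{abstract}

\maketitle

\section{Introduction}

The complex points of a variety defined over $\R$ carry an antiholomorphic involution $\sigma$, and an algebraic vector bundle defined over $\R$ gives a Real vector bundle in the sense of Atiyah \cite{at}. So there is a comparison map
\[
\rho : K_0(X) \to KR^0(X)
\]
from algebraic $K$-theory to $KR$-theory \cite{kw}. Twisted forms of the target classify D-brane charges on orientifolds, and the two theories have much structure in common. Baraglia \cite{bar} constructed a Fourier--Mukai transform in twisted $KR$-theory, a topological version of Mukai's transform \cite{muk}, and showed that it is an isomorphism. Rosenberg \cite{ros} showed that $T$-dualities of torus orientifolds are reflected in derived equivalences of real varieties. These results raise the question of how close the two theories are: which classes in $KR$-theory are algebraic? In this paper we answer the question for Calabi--Yau, abelian and uniruled threefolds.

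By a {\em real variety} we mean a smooth, projective, geometrically connected variety over $\R$. We write $X$ for the manifold of complex points and $X^\sigma$ for the real locus, which may be empty. A class $\xi \in KR^0(X)$ is {\em algebraic} if it lies in the image of $\rho$. It is {\em Hodge} if the Chern character of the underlying complex class lies in $\bigoplus_j H^{j,j}(X)$. Algebraic classes are Hodge, and our first result is a converse.

\begin{theorem}\label{thm:1}
Let $X$ be a real threefold which, as a complex variety, is uniruled or has trivial canonical bundle.\begin{itemize}
\item[(1)] Every Hodge class in $KR^0(X)$ is algebraic. In particular, every torsion class is algebraic.
\item[(2)] If $H^2(X,\cO_X)=0$, then $\rho : K_0(X) \to KR^0(X)$ is surjective.
\end{itemize}
\end{theorem}

Part (2) applies to all real Calabi--Yau threefolds and all real rationally connected threefolds. The difficulty lies in the torsion, which $KR$-theory typically has even when complex $K$-theory has none.

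There is a parallel statement in equivariant cohomology. An algebraic $1$-cycle defined over $\R$ has a class in $H^4_{\Z_2}(X;\Z)$. This class vanishes away from the cycle, so its restriction to any real point of $X$ is zero.

\begin{theorem}\label{thm:2}
Let $X$ be as in Theorem \ref{thm:1}. A class in $H^4_{\Z_2}(X;\Z)$ is the class of an algebraic $1$-cycle defined over $\R$ if and only if its image in $H^4(X;\C)$ has type $(2,2)$ and its restriction to every real point is zero.
\end{theorem}

Theorem \ref{thm:2} gives the {\em real integral Hodge conjecture} for $1$-cycles on $X$, as formulated by Benoist and Wittenberg \cite{bw1}. Over $\C$, the integral Hodge conjecture was proved by Voisin \cite{voi1} for uniruled and Calabi--Yau threefolds, by Grabowski \cite{gra} for abelian threefolds, and by Totaro \cite{tot} for a class containing all threefolds with trivial canonical bundle. Benoist and Wittenberg asked whether the real conjecture holds for uniruled threefolds, Calabi--Yau threefolds and rationally connected varieties \cite[Question 2.16]{bw1}. They proved it for conic bundles, for Fano threefolds without real points and for some del Pezzo fibrations \cite{bw2}. De Gaay Fortman \cite{dgf} used the Fourier transform to prove it modulo torsion for abelian threefolds, and proved it in full for some classes of these, such as those with connected real locus. To our knowledge, the general uniruled, Calabi--Yau and abelian cases were open. We do not treat rationally connected varieties of dimension greater than three.

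The following consequence concerns only the real locus. Its derivation from the real integral Hodge conjecture is due to Benoist and Wittenberg.

\begin{corollary}\label{cor:loops}
Let $X$ be a real threefold which is rationally connected, or is a simply connected Calabi--Yau threefold. Then every class in $H_1(X^\sigma;\Z_2)$ is represented by the real points of an algebraic $1$-cycle.
\end{corollary}

For instance, this holds for every smooth real quartic or quintic in $\mathbb{P}^4$.

The proofs follow Voisin's strategy. We write the given class as the push-forward of a Real line bundle on an ample surface $S \subset X$. We then change the line bundle, without changing its push-forward, and deform $S$ until the line bundle becomes algebraic. Over $\C$ the deformation is supplied by Green's infinitesimal criterion for Noether--Lefschetz loci. Benoist \cite{ben1,ben2} gave a real form of this criterion and verified it in the cases he needed by constructing special curves. The obstacle in general is that the criterion has to hold for a class in the $-1$-eigenspace of $\sigma^*$, on a surface whose real locus has prescribed topology. Voisin's argument gives no control over either condition.

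We avoid the infinitesimal calculation. The Ax--Schanuel theorem of Bakker and Tsimerman \cite{bt} forces {\em every} Noether--Lefschetz locus through a very general point to have the expected dimension. This use of Ax--Schanuel comes from work of Eterovi\'c--Scanlon \cite{es} and Khelifa--Urbanik \cite{ku} on the density of complex Hodge loci; see also \cite{bku}. Since the conclusion holds for every class, it holds for those in the $-1$-eigenspace, and since very general points are dense among the real points, it holds for surfaces of any real topology. The real criterion is thereby reduced to two numerical inequalities (Theorem \ref{thm:nl}).

In the last section we turn to abelian threefolds. Theorem \ref{thm:1} applies to torsors without real points, and the Real $T$-dual of such a torsor is an abelian variety with a non-trivial Real gerbe. Using Baraglia's theorem, we show that Hodge classes are algebraic in the corresponding twisted $KR$-theory (Proposition \ref{prop:tw}).

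\subsection{Structure of the paper}

Section \ref{sec:kr} collects the properties of $KR$-theory and equivariant cohomology that we use. Section \ref{sec:nl} contains the existence theorem for real Noether--Lefschetz loci. In Section \ref{sec:surf} we find surfaces to which it applies. Theorems \ref{thm:1} and \ref{thm:2} and Corollary \ref{cor:loops} are proved in Section \ref{sec:proofs}. Section \ref{sec:ab} is about abelian threefolds and the Real Fourier--Mukai transform.

\section{Real varieties and $KR$-theory}\label{sec:kr}

Let $\Z_+ = \Z$ and $\Z_-$ be the equivariant local systems on which $\sigma$ acts by $+1$ and $-1$. Algebraic bundles, cycles and morphisms are understood to be defined over $\R$. We use the following standard facts, for which we refer to \cite{at,kw} and \cite[Sections 1 and 2]{bw1}.

\begin{itemize}
\item[(1)] Finiteness: the groups $KR^0(X)$ and $H^j_{\Z_2}(X;\Z_\pm)$ are finitely generated. By transfer, the forgetful map $KR^0(X) \to K^0(X)$ has torsion kernel, and $H^j_{\Z_2}(X;\Z_\pm) \otimes \R$ is the $\pm 1$-eigenspace of $\sigma^*$ on $H^j(X;\R)$.

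\item[(2)] Line bundles: Real line bundles are classified by $c_1 \in H^2_{\Z_2}(X;\Z_-)$. A Real line bundle is algebraic if and only if the image of $c_1$ in $H^2(X;\C)$ has type $(1,1)$. This real Lefschetz theorem follows from the equivariant exponential sequence and GAGA.

\item[(3)] Push-forward: a morphism $f : Y \to X$ of smooth projective $\R$-schemes induces a map $f_! : KR^0(Y) \to KR^0(X)$ and Gysin maps $f_*$ in equivariant cohomology. They satisfy the projection formula, and $f_*$ is compatible with cycle classes. If $f$ is an embedding, then by the Thom isomorphism their images consist of the classes which vanish on $X \setminus Y$.

\item[(4)] Riemann--Roch: $f_! \circ \rho = \rho \circ f_*$, where $f_*$ is the push-forward in algebraic $K$-theory. This is the Real form of \cite{bfm}. Its proof, by deformation to the normal cone and the projective bundle theorem, takes place over $\R$; compare \cite[Theorem 1.2.3]{lm}. In particular, $f_!$ preserves algebraic classes.
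\end{itemize}

Every class $\xi \in KR^0(X)$ has a rank and a determinant $\det \xi$, which is a Real line bundle. We call $\xi$ {\em special} if its rank is zero and $\det \xi$ is trivial. For any $\xi$ we have
\begin{equation}\label{equ:split}
\xi = (\operatorname{rk}\xi - 1) + [\det \xi] + \xi', \qquad \xi' \text{ special}.
\end{equation}

We call a finite $\Z_2$-CW complex {\em thin} if it has dimension at most three and its fixed set is homotopy equivalent to a graph. The graph may be disconnected or empty.

\begin{lemma}\label{lem:thin}
Let $Z$ be a thin complex.
\begin{itemize}
\item[(1)] Every special class in $KR^0(Z)$ is zero.
\item[(2)] A class in $H^4_{\Z_2}(Z;\Z)$ which vanishes at every fixed point is zero.
\end{itemize}
\end{lemma}
\begin{proof}
(1) A special class has the form $[E] - N$, where $E$ is a Real Hermitian bundle of rank $N$ with a Real trivialisation of $\det E$. Over $Z^\sigma$, the bundle $E$ is the complexification of an oriented real bundle. This real bundle is trivial, since $Z^\sigma$ is homotopy equivalent to a graph. So the $SU(N)$-frame bundle of $E$ has an equivariant section over $Z^\sigma$. The remaining cells have dimension at most three and are exchanged in pairs. As $SU(N)$ is $2$-connected, we can extend the section over one cell of each pair, and over the other by equivariance. Hence $E$ is trivial.

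(2) We have $H^4_{\Z_2}(Z,Z^\sigma;\Z) = H^4(Z/\sigma, Z^\sigma;\Z) = 0$. So $H^4_{\Z_2}(Z;\Z)$ injects into $H^4(Z^\sigma \times B\Z_2;\Z)$. Since $Z^\sigma$ is homotopy equivalent to a graph and $H^3(B\Z_2;\Z) = 0$, this group is $H^0(Z^\sigma; H^4(B\Z_2;\Z))$.
\end{proof}

\begin{lemma}\label{lem:points}
On a real surface $S$, every special class in $KR^0(S)$ is algebraic.
\end{lemma}
\begin{proof}
Let $Y \subset S$ consist of a pair of conjugate non-real points and one point from each component of $S^\sigma$. Let $Z$ be the complement of a small invariant open neighbourhood of $Y$, made up of balls. Then $Z$ is a connected $4$-manifold with non-empty boundary. Each component of $Z^\sigma$ is a surface with non-empty boundary, so $Z^\sigma$ is homotopy equivalent to a graph.

Triangulate $Z$ equivariantly, so that any simplex preserved by $\sigma$ is fixed pointwise. The simplices of dimensions $3$ and $4$ are then permuted freely. Working inwards from the boundary, we can collapse all the $4$-simplices in conjugate pairs. Thus $Z$ retracts equivariantly onto a thin complex.

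By Lemma \ref{lem:thin}, a special class vanishes on $Z$, so it is pushed forward from $KR^0(Y)$. All classes in $KR^0(Y)$ are algebraic, and the result follows from Riemann--Roch.
\end{proof}

\section{Real Noether--Lefschetz loci}\label{sec:nl}

\subsection{Vanishing cohomology}

Let $X$ be a real threefold and $\cL$ a very ample algebraic line bundle on $X$. Let $B \subset |\cL|$ be the open set of smooth surfaces. It is a connected complex manifold, and its real locus $B^\sigma$ parametrises the surfaces defined over $\R$. For $t \in B$, let $i_t : S_t \to X$ be the corresponding surface and set
\[
V_t = \ker\left( i_{t*} : H^2(S_t;\R) \to H^4(X;\R) \right).
\]
The map $i_{t*} i_t^* : H^2(X;\R) \to H^4(X;\R)$ is the cup product with $c_1(\cL)$, which is an isomorphism by the hard Lefschetz theorem. So there is an orthogonal decomposition of Hodge structures, defined over $\Q$,
\begin{equation}\label{equ:van}
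H^2(S_t;\R) = i_t^* H^2(X;\R) \oplus V_t.
\end{equation}
The $V_t$ underlie a polarised integral variation of Hodge structure on $B$. Over a ball $\Delta \subset B$ we identify them with a single vector space $V$. We write
\[
F_t = V_t^{2,0} \oplus V_t^{1,1} = (V_t^{2,0})^\perp \subset V_\C.
\]
These subspaces depend holomorphically on $t$.

Let $p = \dim V_t^{2,0}$ and let $\check{D}$ be the variety of isotropic $p$-planes in $V_\C$. The {\em period map} $\varphi : \Delta \to \check{D}$ is given by $\varphi(t) = V_t^{2,0}$. Let $r$ be its generic rank. For $\lambda \in V_\C$, the {\em Noether--Lefschetz locus} of $\lambda$ is
\[
NL_\lambda = \{ t \in \Delta \; | \; \lambda \in F_t \}.
\]
It is cut out by $p$ holomorphic equations. Note that we allow $\lambda$ to be any complex class.

\subsection{Loci of the expected dimension}

We need the following form of the Ax--Schanuel theorem. It is obtained by applying \cite[Theorem 1.1]{bt} to the subvariety $B \times W$ of $B \times \check{D}$.

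\begin{theorem}[Bakker--Tsimerman]\label{thm:as}
Suppose that $\dim V > 2p$ and that the Zariski closure of the monodromy group contains $SO(V)$. Let $W \subset \check{D}$ be an irreducible algebraic subvariety. Let $Z$ be an irreducible component of $\varphi^{-1}(W)$ with
\[
\operatorname{codim}_\Delta Z < \operatorname{codim}_{\check{D}} W.
\]
Then $\varphi(Z)$ lies in a proper weak Mumford--Tate subdomain. That is, it lies in an orbit $M(\R)x$ which is not open in $\check{D}$, where $x$ is a point of the period domain and $M$ is a normal $\Q$-subgroup of the Mumford--Tate group $MT(x)$.
\end{theorem}

A property holds for {\em very general} $t$ if it holds outside a countable union of proper closed analytic subsets of $\Delta$. The next argument follows \cite{es,ku}.

\begin{proposition}\label{prop:dim}
Suppose that $r \ge p \ge 2$. For very general $t_0 \in \Delta$ and every non-zero $\lambda \in V^{1,1}_{t_0}$, the locus $NL_\lambda$ has codimension $p$ at $t_0$.
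\end{proposition}
\begin{proof}
We may assume that $V^{1,1}_t \neq 0$. Then $\dim V \ge 2p + 1 \ge 5$, so the Lie algebra $\mathfrak{so}(V_\C)$ is simple.

By a theorem of Deligne \cite[\S 4.4]{del2}, the monodromy group of the vanishing cohomology is either finite or Zariski dense in $O(V)$. If it were finite, the theorem of the fixed part would make $\varphi$ constant, contrary to $r > 0$. So it is Zariski dense. For very general $t_0$, the Mumford--Tate group of $V_{t_0}$ contains a subgroup of finite index in the monodromy group \cite[Proposition 7.5]{del1}. It therefore contains $SO(V)$. We take $t_0$ with this property, and such that $d\varphi$ has rank $r$ at $t_0$.

Let $W_\lambda \subset \check{D}$ be the variety of planes orthogonal to $\lambda$, so that $NL_\lambda = \varphi^{-1}(W_\lambda)$. It is the zero locus of the section $\langle \, \cdot \, , \lambda \rangle$ of the dual tautological bundle. The tangent space of $\check{D}$ at $\varphi(t_0)$ contains $\operatorname{Hom}(V_{t_0}^{2,0}, V_{t_0}^{1,1})$. On this subspace, the derivative of the section is $A \mapsto \langle A(\cdot), \lambda \rangle$. This is onto $(V_{t_0}^{2,0})^*$, because $\lambda \neq 0$ and the form is non-degenerate on $V_{t_0}^{1,1}$. Hence $W_\lambda$ is smooth of codimension $p$ at $\varphi(t_0)$. Let $W$ be its component through this point.

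Suppose that $NL_\lambda$ has a component $Z$ through $t_0$ of codimension less than $p$. By Theorem \ref{thm:as}, $\varphi(Z)$ lies in a non-open orbit $M(\R)x$. The Hodge structure $\varphi(t_0)$ is conjugate to $x$ by an element of $MT(x)(\R)$. So its Mumford--Tate group is contained in $MT(x)$, and thus $SO(V) \subset MT(x)$.

The Lie algebra of $M$ is therefore a subalgebra of $\mathfrak{so}(V) \oplus \R \cdot 1$ normalised by $\mathfrak{so}(V)$. It does not contain $\mathfrak{so}(V)$, since the orbit is not open. By simplicity, it consists of scalars. So the orbit is finite and $\varphi$ is constant on $Z$. But $d\varphi$ has rank $r$ at $t_0$, so $Z$ has codimension at least $r \ge p$. This is a contradiction.
\end{proof}

\subsection{The real criterion}

Now let $\Delta$ be a small $\sigma$-invariant ball centred at a point $t_1 \in B^\sigma$. For $t \in \Delta^\sigma$ the surface $S_t$ is real, and $\sigma^*$ acts on $V$ by an involution which does not depend on $t$. Let $V^\pm$ be its eigenspaces. Since $\sigma$ is antiholomorphic, the complex linear extension of $\sigma^*$ preserves $V_t^{1,1}$ and exchanges $V_t^{2,0}$ with $V_t^{0,2}$.

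\begin{theorem}\label{thm:nl}
Suppose that $r \ge p \ge 2$ and that $\dim V^- > p$. Then the set
\[
C = \{ \lambda \in V^- \; | \; \lambda \in V_t^{1,1} \text{ for some } t \in \Delta^\sigma \}
\]
contains a non-empty open cone in $V^-$.
\end{theorem}
\begin{proof}
Consider the holomorphic family of linear maps $V^-_\C \to V_\C/F_t$. For real $t$ the map is surjective, since for $u \in V_t^{0,2}$ the vector $u - \sigma^* u \in V^-_\C$ has the same image as $u$. After shrinking $\Delta$, it is surjective for all $t \in \Delta$. So
\[
I = \{ (t,\lambda) \in \Delta \times V^-_\C \; | \; \lambda \in F_t \}
\]
is a holomorphic vector bundle over $\Delta$ of rank $\dim V^- - p > 0$. In particular, $I$ is a connected complex manifold and
\begin{equation}\label{equ:dimI}
\dim I = \dim B + \dim V^- - p.
\end{equation}

Suppose $t$ is real and $\lambda \in I_t$. Then $\lambda = -\sigma^*\lambda$ lies in both $F_t$ and $\sigma^* F_t = \overline{F_t}$. Hence $I_t = V^-_\C \cap V_t^{1,1}$, which is the complexification of $V^- \cap V_t^{1,1}$. It follows that
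\[
I_\R = I \cap (\Delta^\sigma \times V^-)
\]
is a totally real submanifold of $I$, whose real dimension equals the complex dimension of $I$. Let $\pi : I \to V^-_\C$ be the projection. Then $\pi(I_\R) \subset C$.

A proper closed analytic subset of $\Delta$ meets $\Delta^\sigma$ in a nowhere dense set. By Baire's theorem, we can choose a point $t_0 \in \Delta^\sigma$ to which Proposition \ref{prop:dim} applies. Choose a non-zero $\lambda_0 \in I_{t_0} \subset V_{t_0}^{1,1}$. The fibre of $\pi$ over $\lambda_0$ is $NL_{\lambda_0}$, and so it has dimension $\dim B - p$ at $(t_0,\lambda_0)$.

The local fibre dimension of a holomorphic map is upper semicontinuous. Hence the generic fibre dimension of $\pi$ is at most $\dim B - p$. By (\ref{equ:dimI}), the generic rank of $\pi$ is $\dim V^-$. In other words, $\pi$ is a submersion outside a proper analytic subset of $I$.

Such a subset cannot contain $I_\R$, by the identity principle. So $\pi$ is a submersion at some $y \in I_\R$. At this point $T_y I = T_y I_\R \otimes \C$, and $d\pi$ is the complexification of the derivative of $\pi : I_\R \to V^-$. Therefore the latter map is also a submersion at $y$, and $C$ has an interior point. As $C$ is invariant under scaling, it contains an open cone.
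\end{proof}

\section{Surfaces in real threefolds}\label{sec:surf}

In this section, $X$ is a real threefold with a very ample algebraic line bundle $H$ such that
\begin{equation}\label{equ:hyp}
K_X \text{ is trivial} \quad \text{or} \quad K_X \cdot H^2 < 0.
\end{equation}
We apply Section \ref{sec:nl} with $\cL = H^{2k}$ for large $k$.

\subsection{The rank of the period map}

We use Green's local Torelli theorem \cite{gre}. It states that if $\cL$ is sufficiently ample and $S \in |\cL|$ is smooth, then the map
\[
H^1(S,T_S) \to \operatorname{Hom}(H^{2,0}(S), H^{1,1}(S))
\]
is injective.

\begin{lemma}\label{lem:rank}
For all large $k$ we have $r \ge p \ge 2$.
\end{lemma}
\begin{proof}
Let $S = \{ f = 0 \}$ be a smooth member of $|\cL|$. The adjunction sequence and Kodaira vanishing give
\[
h^0(K_S) = h^0(K_X \otimes \cL) - h^0(K_X) + h^1(K_X).
\]
Since $h^1(K_X) = h^{2,0}(X)$, it follows from (\ref{equ:van}) that
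\begin{equation}\label{equ:p}
p = h^0(K_X \otimes \cL) - h^0(K_X).
\end{equation}
In particular, $p \ge 2$ for large $k$.

The tangent space of $B$ at $S$ is $T = H^0(X,\cL)/\C f$. This is the kernel of the coboundary map $\delta : H^0(S,\cL|_S) \to H^1(X,\cO_X)$. Suppose that $u \in T$ and $d\varphi(u) = 0$. The first summand in (\ref{equ:van}) is constant, so $u$ is also in the kernel of the derivative of the period map of $H^2(S)$. By Green's theorem, the Kodaira--Spencer class of $u$ is zero. So $u$ comes from $H^0(S,T_X|_S)$. For large $k$ we have $H^1(X,T_X \otimes \cL^{-1}) = 0$. Hence $u = v(f)|_S$ for a holomorphic vector field $v$ on $X$.

Suppose that $K_X \cdot H^2 < 0$. We have shown that $r \ge h^0(\cL) - 1 - h^0(T_X)$. By (\ref{equ:p}) and Riemann--Roch,
\[
h^0(\cL) - p = -\tfrac{1}{2} K_X \cdot \cL^2 + O(k).
\]
This tends to infinity with $k$, so $r \ge p$ for large $k$.

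Suppose that $K_X$ is trivial. Then $p = h^0(\cL) - 1 = \dim B$, and we have to show that $u = 0$. Let $g_{ab}$ be transition functions for $\cL$. The class $\delta(u)$ is represented, up to sign, by the cocycle $v(\log g_{ab})$. So it is a non-zero multiple of the Dolbeault class of $\iota_v \omega$, where $\omega$ is a K\"ahler form representing $c_1(\cL)$. Since $\delta(u) = 0$, the form $\iota_v \omega$ is $\overline{\partial}$-exact.

Let $\Omega$ be a holomorphic volume form. Contracting $\Omega \wedge \omega = 0$ with $v$ gives $\iota_v \Omega \wedge \omega = \Omega \wedge \iota_v \omega$. Thus $[\iota_v \Omega] \smallsmile [\omega] = 0$ in $H^{3,1}(X)$. By the hard Lefschetz theorem, the holomorphic $2$-form $\iota_v \Omega$ is zero. Hence $v = 0$ and $u = 0$.
\end{proof}

\subsection{Choice of the real locus}

We now fix the topology of the real locus of the surface while letting its degree grow.

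\begin{lemma}\label{lem:choice}
For all large $k$ there is a surface $S = S_{t_1}$, with $t_1 \in B^\sigma$, such that:
\begin{itemize}
\item[(1)] $X \setminus S$ is equivariantly homotopy equivalent to a thin complex.
\item[(2)] $\dim V^- > p$.
\end{itemize}
\end{lemma}
\begin{proof}
The real locus $X^\sigma$ is a closed $3$-manifold, possibly empty. Choose a Morse function $h$ on it which is negative at the critical points of index $0,1$ and positive at those of index $2,3$. Then $\Sigma = h^{-1}(0)$ is a closed surface, and $X^\sigma \setminus \Sigma$ is a union of open handlebodies.

Embed $X$ in $\mathbb{P}^N$ using $H$ and set $q = x_0^2 + \cdots + x_N^2$. By the Weierstrass theorem, $h$ can be approximated in the $C^1$-topology by a function $f/q^k$, with $f$ a real homogeneous polynomial of degree $2k$. Multiplying $f$ by powers of $q$, we may take $k$ to be any large integer. Since $B^\sigma$ is dense in the real points of $|\cL|$, we may perturb $f$ so that $S = \{ f = 0 \} \subset X$ is smooth. Then $S^\sigma$ is isotopic to $\Sigma$ in $X^\sigma$.

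(1) Using the Fubini--Study metric, $-\log \| f \|^2$ is an invariant, strictly plurisubharmonic exhaustion of $X \setminus S$, with no critical points near $S$. After a $C^2$-small invariant perturbation with compact support, it is a Morse function \cite{was} and is still strictly plurisubharmonic. Its critical points therefore have index at most three. By equivariant Morse theory, $X \setminus S$ is equivariantly homotopy equivalent to a finite $\Z_2$-CW complex of dimension at most three. The fixed set is homotopy equivalent to $X^\sigma \setminus \Sigma$, and hence to a graph.

(2) The Lefschetz number of $\sigma$ on $S$ is $\chi(S^\sigma) = \chi(\Sigma)$, which does not depend on $k$. By the Lefschetz hyperplane theorem and (\ref{equ:van}), the complement of $V$ in $H^*(S;\R)$ has dimension independent of $k$. So the trace $\dim V^+ - \dim V^-$ is bounded as $k \to \infty$. On the other hand, $\chi(S) = \cL^3 + O(k^2)$ by adjunction. Together with (\ref{equ:p}), this gives
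\[
\dim V^- = \tfrac{1}{2} \cL^3 + O(k^2), \qquad p = \tfrac{1}{6} \cL^3 + O(k^2).
\]
Since $\cL^3 = 8k^3 H^3$, we have $\dim V^- > p$ for large $k$.
\end{proof}

\subsection{Deforming a Real line bundle}

Fix $k$ and $i : S \to X$ as in Lemmas \ref{lem:rank} and \ref{lem:choice}, and let $\Delta$ be a small invariant ball about $t_1$. The surfaces $S_t$ for $t \in \Delta^\sigma$ are equivariantly isotopic in $X$. So we may identify their equivariant cohomology groups and their $KR$-groups with those of $S$, compatibly with the push-forward maps to $X$.

\begin{proposition}\label{prop:move}
Let $\beta \in H^2_{\Z_2}(S;\Z_-)$ be a class such that $i_* \beta$ has type $(2,2)$, and let $m \ge 1$. Then there exist $\nu \in H^2_{\Z_2}(S;\Z_-)$ and $t \in \Delta^\sigma$ such that $i_* \nu$ is torsion and $\beta + m\nu$ is the first Chern class of an algebraic line bundle on $S_t$.
\end{proposition}
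\begin{proof}
Using (\ref{equ:van}), write the image of $\beta$ in $H^2(S;\R)$ as $i^* \beta_0 + \beta_1$. The decomposition is preserved by $\sigma^*$, so $\beta_1 \in V^-$. The class $c_1(\cL) \smallsmile \beta_0 = i_* \beta$ has type $(2,2)$. By hard Lefschetz, $\beta_0$ has type $(1,1)$. Hence $i_t^* \beta_0$ has type $(1,1)$ for all $t$.

By fact (1) of Section \ref{sec:kr}, the classes $\nu \in H^2_{\Z_2}(S;\Z_-)$ with $i_* \nu$ torsion map onto a lattice $\Lambda$ of full rank in $V^-$. Theorem \ref{thm:nl} applies, so $C$ contains an open cone. An open cone contains balls of arbitrarily large radius, and therefore meets $\beta_1 + m\Lambda$. Thus for some such $\nu$ and some $t \in \Delta^\sigma$, the class $\beta + m\nu$ has type $(1,1)$ on $S_t$. Now apply the real Lefschetz theorem.
\end{proof}

\section{Algebraicity of Hodge classes}\label{sec:proofs}

\subsection{Reduction of the uniruled case}

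The following is the real form of an observation of Voisin \cite{voi1}.

\begin{lemma}\label{lem:mmp}
Let $X$ be a uniruled real threefold. Then there is a birational morphism $f : X' \to X$ of real threefolds and a very ample algebraic line bundle $H$ on $X'$ such that $K_{X'} \cdot H^2 < 0$.
\end{lemma}
\begin{proof}
By the minimal model program over $\R$ \cite{kol}, $X$ is birational to a Mori fibre space $\pi : Y \to Z$. Thus $Y$ has terminal singularities, $\dim Z \le 2$ and $-K_Y$ is $\pi$-ample. Let $A$ be the pullback of an ample divisor on $Z$, with $A = 0$ if $Z$ is a point. For large $n$, the $\Q$-divisor $H_Y = -K_Y + nA$ is ample, and
\[
-K_Y \cdot H_Y^2 = (-K_Y)^3 + 2n (-K_Y)^2 \cdot A + n^2 (-K_Y) \cdot A^2.
\]
This is a polynomial in $n$ of degree $\dim Z$. Its leading coefficient is positive because $-K_Y$ is ample on the fibres. So $K_Y \cdot H_Y^2 < 0$ for large $n$.

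Choose a real threefold $X'$ with birational morphisms $f : X' \to X$ and $g : X' \to Y$. Then $g^* H_Y$ is nef and $K_{X'} \cdot (g^* H_Y)^2 = K_Y \cdot H_Y^2 < 0$. Add a small ample $\Q$-divisor to $g^* H_Y$ and take a suitable multiple.
\end{proof}

Pullback by $f$ preserves the hypotheses on the classes in Theorems \ref{thm:1} and \ref{thm:2}, and push-forward preserves algebraic classes. In equivariant cohomology we have $f_* f^* = id$. In $KR$-theory we have $f_! 1 = \rho[Rf_* \cO_{X'}] = 1$, so $f_! f^* = id$ by the projection formula. It therefore suffices to prove both theorems under the assumption (\ref{equ:hyp}). We fix $i : S \to X$ as in Proposition \ref{prop:move}.

\subsection{Cycle classes}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The conditions are necessary, as noted in the introduction. Conversely, let $\alpha \in H^4_{\Z_2}(X;\Z)$ have type $(2,2)$ and vanish at every real point. By Lemmas \ref{lem:thin} and \ref{lem:choice}, $\alpha$ vanishes on $X \setminus S$. So $\alpha = i_* \beta$ for some $\beta \in H^2_{\Z_2}(S;\Z_-)$.

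Apply Proposition \ref{prop:move}, with $m$ the order of the torsion subgroup of $H^4_{\Z_2}(X;\Z)$. We obtain $t$, $\nu$ and an algebraic line bundle $L$ on $S_t$ such that
\[
\alpha = i_*(\beta + m\nu) = i_{t*} c_1(L).
\]
Thus $\alpha$ is the class of a divisor of $L$, regarded as a $1$-cycle on $X$.
\end{proof}

\subsection{Classes in $KR$-theory}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $Q$ be the cokernel of $\rho : K_0(X) \to KR^0(X)$. For $\beta \in H^2_{\Z_2}(S;\Z_-)$, let $L_\beta$ be the corresponding Real line bundle and set
\[
\psi(\beta) = i_! [L_\beta] \in Q.
\]
The class $i_! 1$ is algebraic, and so is $i_! \eta$ for any special $\eta$, by Lemma \ref{lem:points}. Since $[L_{\beta + \beta'}] - [L_\beta] - [L_{\beta'}] + 1$ is special, $\psi$ is a homomorphism. The Chern character satisfies
\begin{equation}\label{equ:ch}
ch\left( i_! ([L_\beta] - 1) \right) = i_* \beta \quad \text{modulo } H^6(X;\Q).
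\end{equation}

We claim that if $i_* \nu$ is torsion, then $\psi(\nu)$ is torsion. By (\ref{equ:ch}), the Chern character of $i_!([L_\nu] - 1)$ lies in $H^6(X;\Q)$. This group is spanned by the Chern character of a conjugate pair of points. So a non-zero multiple of $i_!([L_\nu] - 1)$ differs from an algebraic class by a class with zero Chern character. The latter is torsion by fact (1) of Section \ref{sec:kr}, which proves the claim.

Now let $\xi \in KR^0(X)$ be Hodge. Then $\det \xi$ is algebraic, by the real Lefschetz theorem. By (\ref{equ:split}) we may assume that $\xi$ is special. Lemmas \ref{lem:thin} and \ref{lem:choice} then show that $\xi$ vanishes on $X \setminus S$, so $\xi = i_! \eta$ for some $\eta \in KR^0(S)$. Applying (\ref{equ:split}) to $\eta$, we find that the image of $\xi$ in $Q$ is $\psi(\beta)$, where $\beta = c_1(\det \eta)$. As $\xi$ is Hodge and algebraic classes are Hodge, (\ref{equ:ch}) shows that $i_* \beta$ has type $(2,2)$.

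Apply Proposition \ref{prop:move}, with $m$ the order of the torsion subgroup of $Q$. By the claim, $\psi(\beta) = \psi(\beta + m\nu)$. The line bundle $L_{\beta + m\nu}$ is algebraic on $S_t$, so its push-forward is algebraic and $\psi(\beta + m\nu) = 0$. Hence $\xi$ is algebraic, which proves (1).

If $H^2(X,\cO_X) = 0$, then $H^2(X;\C) = H^{1,1}(X)$ and, by duality, $H^4(X;\C) = H^{2,2}(X)$. So every class is Hodge, and (2) follows from (1).
\end{proof}

\begin{remark}
When $K_X$ is trivial, the inequality $r \ge p$ is an equality. If $K_X$ is a non-trivial torsion line bundle, then (\ref{equ:p}) gives $p = \dim B + 1$ and the argument fails. In that case the integral Hodge conjecture can fail already over $\C$ \cite{bo}.
\end{remark}

\subsection{Loops in the real locus}

\begin{proof}[Proof of Corollary \ref{cor:loops}]
In both cases $X$ is simply connected and $H^2(X,\cO_X) = 0$. Since $X^\sigma$ has dimension three, the K\"unneth formula gives
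\[
H^4_{\Z_2}(X^\sigma;\Z) \cong H^0(X^\sigma;\Z_2) \oplus H^2(X^\sigma;\Z_2).
\]
The first component is restriction to points. For the class of an algebraic $1$-cycle, the second component is Poincar\'e dual to the class of its real points \cite[Section 1]{bw1}. By Theorem \ref{thm:2}, it suffices to show that every class in $H^4_{\Z_2}(X^\sigma;\Z)$ extends to $X$.

Let $Y = (X \setminus X^\sigma)/\sigma$. As $X^\sigma$ has codimension three, $X \setminus X^\sigma$ is simply connected, and so $\pi_1(Y) = \Z_2$. The involution reverses the orientation of $X$, so the orientation local system of the $6$-manifold $Y$ is $\Z_-$. The obstruction to extending a class lies in
\[
H^5_{\Z_2}(X,X^\sigma;\Z) \cong H^5_c(Y;\Z) \cong H_1(Y;\Z_-) \cong H_1(\Z_2;\Z_-) = 0. \qedhere
\]
\end{proof}

\section{Abelian threefolds and the Real Fourier--Mukai transform}\label{sec:ab}

In this section, $X$ is a real threefold whose underlying complex variety is an abelian variety. We begin with an example showing the amount of torsion covered by Theorem \ref{thm:1}.

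\begin{example}
Suppose that $X^\sigma$ has eight components. As a Real space, $X$ is a product of three circles with trivial involution and three circles with a reflection. By the Thom isomorphism, $KR^0(X)$ is a sum of $\binom{3}{a}\binom{3}{b}$ copies of $KO^{b-a}(pt)$, for $0 \le a,b \le 3$. The terms with $a - b = 1$ and $a - b = 2$ contribute $15$ and $6$ copies of $\Z_2$. So the torsion subgroup is $(\Z_2)^{21}$. All of it is algebraic, whatever the polarisation of $X$.
\end{example}

We now allow $X^\sigma$ to be empty. For a vector bundle $E$ on a Real space, write $E^\dagger = \sigma^* \overline{E}$. Let $\widehat{X} = \operatorname{Pic}^0(X)$, with the involution $L \mapsto L^\dagger$. Let $p_X$ and $\widehat{p}$ be the projections from $X \times \widehat{X}$ to $X$ and $\widehat{X}$. Let $\cP$ be the holomorphic Poincar\'e bundle, normalised at some complex point of $X$.

The bundle $\cP^\dagger$ is also a Poincar\'e bundle. So there is an isomorphism $u : \cP^\dagger \to \cP \otimes \widehat{p}^* N$, for some $N \in \operatorname{Pic}^0(\widehat{X})$. The composition $u u^\dagger$ is given by a trivialisation $\epsilon$ of $N \otimes N^\dagger$. The pair $(N,\epsilon)$ defines a Real gerbe $\cG$ on $\widehat{X}$, with respect to the cover $\widehat{X} \times \{0,1\}$. A {\em $\cG$-twisted Real bundle} is a bundle $E$ on $\widehat{X}$ with an isomorphism $u_E : E^\dagger \to E \otimes N$ such that $u_E u_E^\dagger = 1 \otimes \epsilon$. Such a bundle has a class in $KR^0(\widehat{X},\cG)$.

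We call a class in $KR^0(\widehat{X},\cG)$ {\em algebraic} if it is a difference of classes of holomorphic twisted Real bundles. It is {\em Hodge} if its underlying class in $K^0(\widehat{X})$ has Chern character of Hodge type.

Since $N$ is topologically trivial, $\cG$ is an affine gerbe in the sense of \cite{bar}. The bundle $\cP$ trivialises $\widehat{p}^* \cG$, and this trivialisation has the Poincar\'e property. So $X$, with the trivial gerbe, is Real $T$-dual to $(\widehat{X},\cG)$. Baraglia's theorem \cite[Theorem 1.2]{bar} says in this case that
\[
\Phi : KR^0(X) \to KR^0(\widehat{X},\cG), \qquad \Phi(\zeta) = \widehat{p}_! \left( p_X^* \zeta \otimes \cP \right)
\]
is an isomorphism. The degree shift and the lifting gerbe in that statement cancel here, because the tangent space of $X$ is a complex vector space with a Real structure.

\begin{proposition}\label{prop:tw}
Every Hodge class in $KR^0(\widehat{X},\cG)$ is algebraic.
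\end{proposition}
\begin{proof}
Let $\xi$ be Hodge and write $\xi = \Phi(\zeta)$. On Chern characters, $\Phi$ induces the cohomological Fourier transform, which maps $H^{a,b}(X)$ isomorphically to $H^{3-b,3-a}(\widehat{X})$. So $\zeta$ is Hodge, and hence algebraic by Theorem \ref{thm:1}.

Let $H$ be an ample algebraic line bundle on $X$. Since $[H] - 1$ is nilpotent in $K_0(X)$, the class of any algebraic bundle is an integer combination of its twists by arbitrarily high powers of $H$. By Serre vanishing, $K_0(X)$ is therefore generated by bundles $E$ for which the higher direct images of $p_X^* E \otimes \cP$ under $\widehat{p}$ vanish. For such a bundle, $\widehat{E} = \widehat{p}_*(p_X^* E \otimes \cP)$ is a holomorphic twisted Real bundle. It remains to show that $\Phi[E] = [\widehat{E}]$.

The bundle $E_0 = \cO \oplus N^{-1}$ is a holomorphic twisted Real bundle, the two summands being exchanged by means of $\epsilon$. Its projectivisation $\pi : P \to \widehat{X}$ is a real variety, and the tautological line bundle $T$ on $P$ is twisted by $\pi^* \cG$. Define
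\[
\kappa : KR^0(\widehat{X},\cG) \to KR^0(P), \qquad \kappa(\xi) = \pi^* \xi \otimes T^{-1}.
\]
We have $\pi_! 1 = 1$ by Riemann--Roch. So $\pi_!(\kappa(\xi) \otimes T) = \xi$, and $\kappa$ is injective.

On the real variety $X \times P$, the bundle $E \otimes \cP \otimes T^{-1}$ is untwisted and algebraic. By base change and the projection formula \cite[Section 3]{bar}, its push-forward to $KR^0(P)$ is $\kappa(\Phi[E])$. By Riemann--Roch, the push-forward is also the class of its direct image, which is $\kappa[\widehat{E}]$. Hence $\Phi[E] = [\widehat{E}]$.
\end{proof}

\end{document}
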